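\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\overline{\mathbb D}}
\newcommand{\Mass}{\mathbf M}
\newcommand{\tO}{\widetilde\Omega}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Rop}{Rop}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{On linking numbers and disc packings\\ in the ropelength problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
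We prove that a component of a link of thickness one which has total linking number $n\ge1$ with the other components has length at least $2\pi+P_n$, where $P_n$ is the length of the shortest plane curve enclosing $n$ disjoint open unit discs. The bound is attained for every $n$. It answers a question of Cantarella, Kusner, and Sullivan, and it makes the hexagonal packing bounds for ropelength available for all torus links. The main tool is a version of Thue's theorem for minimal surfaces: a minimal surface passing through points at mutual distance at least $2$ has area at least $2\sqrt3$ per point, regardless of its topology and codimension.
\end{abstract}

\section{Introduction}

\subsection{Thickness and ropelength}
The \emph{thickness} of a link in $\R^3$ is its reach in the sense of Federer \cite{Fed59}, that is, the supremum of all $r$ such that every point at distance less than $r$ from the link has a unique nearest point on it. Links of positive thickness are of class $C^{1,1}$. If the thickness is at least one, then the same is true for every sublink, and distinct components are at distance at least $2$; see \cite{CKS,LSDR}. The \emph{ropelength} $\Rop$ of a link type is the least total length of a representative of thickness at least one.

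A basic question is how much rope a component needs in order to go around a given number of strands. There is an obvious candidate. For $n\ge1$ let
\[
P_n:=\text{the least perimeter of a plane convex set containing $n$ disjoint open unit discs.}
\]
Pass $n$ parallel tubes perpendicularly through an optimal configuration of discs, and wrap one more tube around the bundle. Its core has length $2\pi+P_n$.

\subsection{Two lower bounds and the gap between them}
Let $K$ be a component of a link of thickness one. Cantarella, Kusner, and Sullivan \cite{CKS} proved two lower bounds for its length. First, if the other components can be partitioned into $n$ sublinks, each of them topologically linked with $K$, then
\begin{equation}\label{eq:sharp}
\Len(K)\ge 2\pi+P_n .
\end{equation}
This is the inequality behind their explicit ropelength minimizers. It counts components rather than strands, so it gives only $4\pi$ for a link with two components. Second, if $K$ has total linking number $n$ with the other components, then
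\begin{equation}\label{eq:weak}
\Len(K)\ge 2\pi+2\pi\sqrt n .
\end{equation}
This does count strands, but it ignores the gaps between them. It is weaker than \eqref{eq:sharp} for all $n\ge2$, and already in the leading term, since $P_n/\sqrt n\to(8\sqrt3\,\pi)^{1/2}=6.597\ldots$

They raised the question whether \eqref{eq:sharp} holds under the hypothesis of \eqref{eq:weak}. Their proofs use an intrinsically flat cone spanning $K$. Punctures of this cone by different components are surrounded by disjoint unit discs. One component, however, may puncture the cone many times at nearby points, and it is not clear that $n$ of the punctures are well separated. The question came up again in the work of Klotz, who derived bounds for the torus links $T(Q,Q)$ from \eqref{eq:sharp} in \cite{Klotz1}. He records in \cite{Klotz2} that the corresponding bounds for $T(pQ,Q)$ with $p>1$ are still unproven, for this reason.

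\subsection{Main results}
We answer the question affirmatively. The curve $K$ itself need not be thick, or even embedded.

\begin{theorem}[Sharp linking number bound]\label{thm:main}
Let $J=J_1\cup\dots\cup J_k\subset\R^3$ be a link of thickness at least one, and let $K$ be a closed rectifiable curve with $\dist(K,J)\ge2$. If
$n:=\sum_i|\lk(K,J_i)|\ge1$, then
\[
\Len(K)\ge 2\pi+P_n .
\]
For every $n\ge1$ equality holds for some two-component link $K\cup J$ of thickness one.
\end{theorem}

Oler's inequality \cite{Oler} states that $n$ points in the plane at mutual distance at least $2$, whose convex hull has area $A$ and perimeter $\ell$, satisfy $n\le A/(2\sqrt3)+\ell/4+1$. Since $4\pi A\le\ell^2$, and since $P_n=\ell+2\pi$ for an optimal configuration, we obtain an explicit form of the bound.

\begin{corollary}[Ropelength and linking numbers]\label{cor:rop}
Let $\mathcal L$ be a link type with components $K_i$, and suppose that $n_i:=\sum_{j\ne i}|\lk(K_i,K_j)|\ge1$ for all $i$. Then
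\[
\Rop(\mathcal L)\ \ge\ \sum_i\big(2\pi+P_{n_i}\big)\ \ge\ \sum_i\Big((4-\sqrt3)\pi+\sqrt{8\sqrt3\,\pi(n_i-1)+3\pi^2}\,\Big).
\]
In particular, $\Rop(T(pQ,Q))\ge Q\,(2\pi+P_{p(Q-1)})$ for all $p\ge1$ and $Q\ge2$.
\end{corollary}

We work with minimal surfaces spanning $K$, as Bombieri and Simon \cite{BS} did for Gehring's link problem. The monotonicity formula assigns to each puncture the area $\pi$ of a unit disc, which is the constant in \eqref{eq:weak}. We need the area $2\sqrt3$ of the circumscribed hexagon instead.

\begin{theorem}[Thue's theorem for minimal surfaces]\label{thm:thue}
Let $Z\subset\R^N$ be a finite set of points at mutual distance at least $2$, and let $V:=\{x:\dist(x,Z)\le2/\sqrt3\}$. If $\Sigma$ is a two-dimensional minimal surface without boundary that is properly immersed in an open neighbourhood of $V$ and passes through every point of $Z$, then
\[
\Area(\Sigma\cap V)\ge2\sqrt3\,\#Z .
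\]
\end{theorem}

Large portions of the hexagonal lattice in a plane show that the constant is optimal. The theorem does not follow from the sign of the Gauss curvature alone, because disc packings on surfaces of nonpositive curvature can be denser than the hexagonal one.

These results concern the number of strands that cross a surface. We do not prove the conjecture, also discussed in \cite{Klotz2}, that arbitrary thick links fill at most the fraction $\pi/\sqrt{12}$ of space; for straight cylinders that is a theorem of Bezdek and Kuperberg \cite{BK}. Note also that Theorem~\ref{thm:main} is sharp for one component at a time, whereas the sum in Corollary~\ref{cor:rop} need not be attained.

\subsection{Outline of the paper}
In Section~\ref{sec:minimal} we construct an explicit vector field on truncated Voronoi cells. It gives Theorem~\ref{thm:thue}, and a weighted version of it on covering spaces. In Section~\ref{sec:cover} we pass to the infinite cyclic cover of $\R^3\setminus K$, where the linking number $n$ turns into $n$ distinct lifts of components of $J$.

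The proof of Theorem~\ref{thm:main} then splits into two cases. If $K$ subtends a large angle at some point that is not close to it, then $K$ bounds a surface of small area, and the hexagonal area bound gives more than we need. This is the content of Section~\ref{sec:angle}. Otherwise we show in Section~\ref{sec:disc} that a least-area disc spanning $K$ carries $n$ well separated punctures, and we transplant them to the plane. The examples with equality are constructed in Appendix~\ref{sec:sharp}.

Throughout, $B_r(x)$ is an open ball, and areas of immersed surfaces are counted with multiplicity. We write $\Div_\Pi X$ for the trace on a two-plane $\Pi$ of the quadratic form $v\mapsto\langle DX\,v,v\rangle$. For integral currents and their mass $\Mass$ we refer to \cite{Fed69}. We fix the constants
\begin{equation}\label{eq:constants}
R:=\frac2{\sqrt3}=1.1547\ldots,\qquad c:=\frac{\sqrt3}\pi=0.5513\ldots,\qquad \beta:=\frac32-\frac{9c}4=0.2595\ldots
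\end{equation}

\section{Minimal surfaces through prescribed points}\label{sec:minimal}

\subsection{A vector field on truncated Voronoi cells}\label{sec:field}
Let $\pr\colon\tO\to\Omega$ be a covering of an open set $\Omega\subset\R^N$, equipped with the flat metric, and let $Z\subset\tO$ be finite. We assume the following.
\begin{itemize}
\item[(B)] \textsc{(Balls)} For each $p\in Z$ the closure of $B_R(\pr p)$ lies in $\Omega$. We denote by $\widetilde B(p)$ the lift of $B_R(\pr p)$ through $p$.
\item[(S)] \textsc{(Separation)} If $p\neq q$ and $\widetilde B(p)\cap\widetilde B(q)\ne\emptyset$, then $|\pr p-\pr q|\ge2$. Such points $p,q\in Z$ are called \emph{neighbours}.
\end{itemize}
The intersection of two balls is connected, so $\pr$ is injective on $\widetilde B(p)\cup\widetilde B(q)$ for neighbours $p,q$. We identify this set with its image. If $p_1,p_2,p_3\in\R^N$ have mutual distances at least $2$, then
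\begin{equation}\label{eq:three}
\sum_{i=1}^3|x-p_i|^2\ \ge\ \frac13\sum_{i<j}|p_i-p_j|^2\ \ge\ 4=3R^2\qquad\text{for all }x\in\R^N.
\end{equation}
Hence no point lies in three of the balls $\widetilde B(p)$.

We use the decomposition known from proofs of Thue's theorem in the plane; see \cite{FT,Hales}. Fix $p\in Z$ and write $z=x-p$, $r=|z|$, and $\nu=z/r$. For a neighbour $q$ write $q-p=2ae$ with $|e|=1$ and $1\le a<R$, and put
\[
C_{pq}:=\big\{x:\ r/R\le\langle z,e\rangle/a\le1\big\}.
\]
This is the cone with apex $p$ over the \emph{wall} $W_{pq}=W_{qp}$, the part of the bisector of $p$ and $q$ on which $r\le R$. A direction $\nu$ points into the interior of $C_{pq}$ if and only if $|p+R\nu-q|<R$. By \eqref{eq:three}, the cones at $p$ therefore have disjoint interiors. Let $F_p$ consist of the points with $0<r\le R$ whose direction belongs to none of these cones. The sets $V_p:=\{p\}\cup F_p\cup\bigcup_qC_{pq}$ are the Voronoi cells truncated at radius $R$, and they have disjoint interiors. On $V_p\setminus\{p\}$ define the continuous functions
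\[
\xi:=\begin{cases} r/R&\text{on }F_p,\\ \langle z,e\rangle/a&\text{on }C_{pq},\end{cases}
\qquad\qquad \sigma:=\frac\xi r\in\Big[\frac{\sqrt3}2,1\Big].
\]
Thus $0<\xi\le1$, and $\xi=1$ on $\partial V_p$.

We also need the smooth functions $h$ and $g$ on $[\sqrt3/2,1]$ given by
\[
h(\cos\chi):=2c\,\chi\cot\chi-1\quad(0\le\chi\le\pi/6),\qquad g(\sigma):=\sigma h'(\sigma).
\]
One computes $g(\cos\chi)=2c\cos\chi\,(\chi-\sin\chi\cos\chi)/\sin^3\chi$, so that
\begin{equation}\label{eq:ode}
h(\sqrt3/2)=0,\qquad (1-\sigma^2)\,g=1+h-2c\sigma^2 .
\end{equation}
The identity $\chi-\sin\chi\cos\chi=\int_0^{\sin\chi}2v^2(1-v^2)^{-1/2}\,dv$ gives $\frac43c\,\sigma\le g\le\frac43c$. In particular $h$ is increasing with $h(1)=2c-1$, and
\begin{equation}\label{eq:bounds}
0\le h\le0.103,\qquad 0.63\le g\le0.74 .
\end{equation}

Now define a vector field on $V_p\setminus\{p\}$ by
\begin{equation}\label{eq:field}
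X:=f\,z-H\,\big(z-\langle z,e\rangle e\big),\qquad
f:=\frac{1-\xi^2}2-c\,\frac{1-\xi^4}{r^2},\qquad H:=2\xi^2h(\sigma).
\end{equation}
On $F_p$ we have $H=0$, and the second term is omitted. Outside the cells put $X:=0$.

\begin{lemma}[Tangential divergence]\label{lem:field}
The field $X$ is locally Lipschitz on $\tO\setminus Z$, and $X=-c\,z/r^2+O(r)$ near $p\in Z$. For every two-plane $\Pi$,
\[
\Div_\Pi X\le1\quad\text{on }C_{pq}\setminus\{p\},\qquad\qquad \Div_\Pi X\le1-\beta r^2\quad\text{on }F_p,
\]
where on each piece the derivative is that of the defining formula.
\end{lemma}

\begin{proof}
The formulas agree on the lateral boundary of $C_{pq}$, since $h(\sqrt3/2)=0$. On $\partial V_p$ we have $f=0$. Hence $X$ vanishes on the spherical part of $\partial V_p$, while on $W_{pq}$ it equals $-2h(1/r)\,(x-\frac{p+q}2)$, which is symmetric in $p$ and $q$. So $X$ is continuous and piecewise smooth away from $Z$, and thus locally Lipschitz there. The expansion at $p$ follows from $\xi\le r$.

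On $F_p$ we have $f=\frac12-c/r^2-\beta r^2/4$, and $rf'=2c/r^2-\beta r^2/2>0$ for $r\le R$. Therefore
\[
\Div_\Pi X\le2f+rf'=1-\beta r^2 .
\]

On $C_{pq}$ regard $f$ and $H$ as functions of the independent variables $r$ and $\xi$. Then
\[
rf_r=\frac{2c(1-\xi^4)}{r^2},\quad \xi f_\xi=\xi^2(4c\sigma^2-1),\quad rH_r=-2\xi^2g,\quad \xi H_\xi=\xi^2(4h+2g).
\]
Let $s:=\langle\nu,e\rangle=a\sigma\in[\sigma,1]$. For $v\in\R^N$ put $v_1:=\langle v,\nu\rangle$ and $v_2:=\langle v,e\rangle$. Differentiating \eqref{eq:field} yields $\langle DX\,v,v\rangle=(f-H)|v|^2+M(v)$ with
\begin{align*}
M(v)&=rv_1\Big(f_rv_1+\frac{f_\xi}av_2\Big)+Hv_2^2-(rv_1-a\xi v_2)\Big(H_rv_1+\frac{H_\xi}av_2\Big)\\
&=\frac{2c(1-\xi^4)}{r^2}\,v_1^2+\xi^2\Big(2g\,v_1^2-\Big(\frac\mu s+2gs\Big)v_1v_2+(6h+2g)\,v_2^2\Big),
\end{align*}
where $\mu:=1+4h+2g-4c\sigma^2$. From \eqref{eq:bounds} and $1.65\le4c\sigma^2\le2.21$ we get
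\[
0\le\mu\le2g-0.23\le\sqrt3\,g .
\]
Since $\sqrt3/2\le s\le1$, it follows that $0\le\mu/s+2gs\le4g$. Hence $M$ is positive semidefinite, and its trace on $\Pi$ is at most its full trace
\[
\tr M=\frac{2c(1-\xi^4)}{r^2}+\xi^2\big(4g+6h-\mu-2gs^2\big).
\]
Using \eqref{eq:ode} we conclude that
\begin{align*}
\Div_\Pi X\le2(f-H)+\tr M&=1+2\xi^2\big((1-s^2)g-1-h+2c\sigma^2\big)\\
&=1-2\xi^2g\,(s^2-\sigma^2)\le1 .\qedhere
\end{align*}
\end{proof}

\begin{proposition}[Weighted area bound]\label{prop:weighted}
Assume \textup{(B)} and \textup{(S)}. Let $\Sigma$ be a minimal surface without boundary, properly immersed in an open subset of $\tO$ that contains all cells $V_p$. If $\Sigma$ passes through every point of $Z$, then
\[
2\sqrt3\,\#Z\ \le\ \Area\Big(\Sigma\cap\bigcup_{p,q}C_{pq}\Big)+\sum_{p\in Z}\int_{\Sigma\cap F_p}(1-\beta r^2)\,dA .
\]
\end{proposition}

\begin{proof}
Two Lipschitz fields along $\Sigma$ have the same tangential derivative almost everywhere on the set where they agree. So Lemma~\ref{lem:field} bounds $\Div_\Sigma X$ almost everywhere, even if $\Sigma$ runs inside a wall. Remove from $\Sigma$ a disc of radius $\delta$ about each of the finitely many preimages of $Z$. As $\Sigma$ is minimal and $X$ vanishes outside the cells, the integral of $\Div_\Sigma X$ over the remainder equals the flux of $X$ into these discs. For each disc this flux tends to $2\pi c=2\sqrt3$ as $\delta\to0$.
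\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thue}]
Apply Proposition~\ref{prop:weighted} to the trivial covering.
\end{proof}

\subsection{Two classical estimates}
The first estimate is due to Alexander, Hoffman, and Osserman \cite{AHO}. We need it with multiplicities, and so we recall the proof of Brendle and Hung \cite{BH}.

\begin{lemma}[Prescribed point]\label{lem:point}
Let $\Sigma$ be a compact immersed minimal surface whose boundary avoids $\overline{B_s(m)}$. Let $\Sigma'$ be a union of components of the preimage of $B_s(m)$, and suppose that $y\in B_s(m)$ has at least $j$ preimages in $\Sigma'$. Then
\[
\Area(\Sigma')\ge j\pi\big(s^2-|y-m|^2\big).
\]
\end{lemma}

\begin{proof}
Take $m=0$, put $z:=x-y$ and $Q:=|z|^2+s^2-|x|^2=s^2-|y|^2-2\langle z,y\rangle$, and let
\[
Y:=\tfrac12\big(1-Q/|z|^2\big)\,z+\tfrac12\log\big(Q/|z|^2\big)\,y .
\]
This field vanishes on $\partial B_s(0)$. With $\top$ and $\perp$ denoting tangential and normal parts,
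$\Div_\Sigma Y=1-Q|z^\perp|^2/|z|^4-|y^\top|^2/Q\le1$. Each preimage of $y$ contributes the flux $\pi(s^2-|y|^2)$.
\end{proof}

For a closed curve $K$ and $m\notin K$ let $\Theta(m)$ be the \emph{visual angle} of $K$ at $m$, the length of the radial projection of $K$ onto the unit sphere about $m$. The next lemma is a form of the extended monotonicity formula of Gromov \cite{Gromov} and Ekholm, White, and Wienholtz \cite{EWW}.

\begin{lemma}[Visual angle]\label{lem:visual}
If $\Sigma$ is a compact immersed minimal surface with smooth boundary $K$, and if $0<s<\dist(m,K)$, then
$\Theta(m)\ge2s^{-2}\Area(\Sigma\cap B_s(m))$.
\end{lemma}

\begin{proof}
The field $(x-m)/\max\{s,|x-m|\}^2$ has tangential divergence $2/s^2$ in the ball and nonnegative tangential divergence outside. Its conormal component along $K$ is at most the speed of the radial projection.
\end{proof}

\section{Spanning surfaces in the infinite cyclic cover}\label{sec:cover}

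\subsection{Reduction to analytic curves}
A closed rectifiable curve in $\R^3$ is a uniform limit of embedded real-analytic curves whose lengths exceed its own by arbitrarily little. Close approximations have the same linking numbers with $J$. After dilating the whole configuration by a factor slightly larger than one, it suffices to prove the inequality in Theorem~\ref{thm:main} under the assumption that
\begin{equation}\label{eq:standing}
K\text{ is a regular real-analytic Jordan curve and }\dist(K,J)>2 .
\end{equation}
We assume this until the end of Section~\ref{sec:disc}, and we write
\[
\Len(K)=2\pi\lambda,\qquad d(x):=\dist(x,K),\qquad U:=\{x:\dist(x,J)<1\}.
\]

We shall use the following theorem twice. Cones of total angle at least $2\pi$ are $\mathrm{CAT}(0)$, and so are compact simply connected Riemannian surfaces with boundary and nonpositive Gauss curvature \cite{ABB}.

\begin{theorem}[Reshetnyak's majorization theorem \cite{Resh}]\label{thm:resh}
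For every closed rectifiable curve $\Gamma$ in a $\mathrm{CAT}(0)$ space there are a compact convex set $G\subset\R^2$ and a $1$-Lipschitz map of $G$ into that space which takes $\partial G$ onto $\Gamma$, preserving arclength.
\end{theorem}

If the space is a topological plane or disc and $\Gamma$ is a Jordan curve, then the image contains the region enclosed by $\Gamma$, for reasons of degree. In particular, that region has area at most $\Len(\Gamma)^2/(4\pi)$.

\subsection{Selecting the punctures}\label{sec:select}
Let $\Omega:=\R^3\setminus K$, and let $\pr\colon\tO\to\Omega$ be the infinite cyclic cover defined by the linking number with $K$, with generating deck transformation $\vartheta$. The description of spanning surfaces as boundaries in a covering space is classical; for soap films see Brakke \cite{Brakke}.

If $\lk(K,J_i)\neq0$, then $\pr^{-1}(J_i)$ consists of $|\lk(K,J_i)|$ lines, each invariant under $\vartheta^{\lk(K,J_i)}$. This gives $n$ distinct components $\Lambda_1,\dots,\Lambda_n$ of $\pr^{-1}(J)$. The nearest-point projection provides a deformation retraction of $U\subset\Omega$ onto $J$, and this retraction lifts. Consequently,
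\begin{equation}\label{eq:tubes}
\Lambda_1,\dots,\Lambda_n\text{ lie in different components of }\pr^{-1}(U).
\end{equation}
This is the only place where the thickness of $J$ enters.

Let $S$ be a compactly supported integral current with boundary $K$. Fix a base point in $\pr^{-1}(\Omega\setminus\spt S)$. For $x$ in this set choose a path in $\tO$ from the base point to $x$, and let $u(x)$ be the algebraic intersection number of its projection with $S$. For a closed path in $\Omega$ this number is the linking number with $K$. Hence $u$ is well defined, integer valued, and locally constant, and $u\circ\vartheta=u+1$. Put
\[
\Sigma(S):=\overline{\{u\le0\}}\cap\overline{\{u\ge1\}}\ \subset\ \pr^{-1}(\spt S).
\]

\begin{lemma}[One puncture on each lift]\label{lem:select}
Suppose that near each point of $J$ the current $S$ is a finite, possibly empty, sum of smooth embedded oriented sheets. Then $\Sigma(S)$ meets each of $\Lambda_1,\dots,\Lambda_n$.
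\end{lemma}

\begin{proof}
Near each point of $\Lambda_i$ the function $u$ is densely defined and bounded. So the two closed sets in the definition of $\Sigma(S)$ cover $\Lambda_i$. Both meet $\Lambda_i$, because $\Lambda_i$ is invariant under a nonzero power of $\vartheta$. As $\Lambda_i$ is connected, it meets their intersection.
\end{proof}

\section{Curves with a large visual angle}\label{sec:angle}
In this section we treat curves that satisfy the following condition.
\begin{itemize}
\item[(V)] \textsc{(Large visual angle)} There are $m\in\R^3$ and $D\in[\sqrt3,2]$ such that
\[
d(m)>D\qquad\text{and}\qquad\Big(\frac{\Theta(m)}{2\pi}-1\Big)D\ge1.11 .
\]
\end{itemize}

\subsection{A spanning surface of small area}
As in \cite{CKS} we develop a cone over $K$ and move its boundary inwards. Here the cone angle exceeds $2\pi$, so the boundary shortens faster than it would in the plane.

\begin{lemma}[Cone estimate]\label{lem:cone}
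Let $0<t<D<d(m)$, and let $\Theta(m)\ge2\pi(1+\varepsilon)$ with $\varepsilon\ge0$. Then $\lambda\ge(1+\varepsilon)D$, and there are integral currents $T,T'$ such that $T+T'$ has boundary $K$, $\spt T'\subset\{d\le t\}$, and
\[
\Mass(T)\le\pi(\lambda-t-\varepsilon D)^2+\pi\varepsilon(D-t)^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the flat cone of total angle $\Theta:=\Theta(m)$, with polar coordinates $(r,\theta)$. Let $\omega(\theta)$ be the radial projection of $K-m$ onto the unit sphere, parametrized by arclength. The map $\Psi(r,\theta):=m+r\omega(\theta)$ is $1$-Lipschitz. By analyticity, $K$ is radial at only finitely many points. It therefore develops into a Jordan curve of length $2\pi\lambda$ in $\mathcal C$, which bounds a compact star-shaped region $E\supset\{r\le D\}$.

For $\varphi\in\R/\Theta\mathbb Z$ and $s>0$ consider the open half-plane
\[
\mathcal H(\varphi,s):=\{(r,\theta):|\theta-\varphi|<\pi/2,\ r\cos(\theta-\varphi)>s\}.
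\]
Its boundary is a complete geodesic, and its complement is convex. Crofton's formula is local, so for rectifiable curves $\Gamma\subset\mathcal C$ avoiding the vertex it reads
\begin{equation}\label{eq:crofton}
2\Len(\Gamma)=\int_0^\Theta\!\!\int_0^\infty\#\big(\Gamma\cap\partial\mathcal H(\varphi,s)\big)\,ds\,d\varphi .
\end{equation}
Let $k(\varphi)\ge D$ be the least $s$ for which $\mathcal H(\varphi,s)$ misses $E$. For $s<k(\varphi)$ the curve $\partial E$ meets $\partial\mathcal H(\varphi,s)$ at least twice, whence $\int_0^\Theta k\,d\varphi\le2\pi\lambda$.

For $0\le s<D$ the set
\[
G_s:=\mathcal C\setminus\bigcup_\varphi\mathcal H(\varphi,k(\varphi)-s)
\]
is compact and convex, and it contains the vertex in its interior. If $s>0$, it consists of the points at distance at least $s$ from $\mathcal C\setminus G_0$. Almost every line meets $\partial G_s$ at most twice, so \eqref{eq:crofton} gives
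\[
\Len(\partial G_s)\le\int_0^\Theta(k-s)\,d\varphi\le2\pi\big(\lambda-(1+\varepsilon)s\big).
\]
In particular $\lambda\ge(1+\varepsilon)D$. Apply the coarea formula on $G_t\setminus G_s$ and the isoperimetric inequality to $G_s$, and let $s\to D$. This yields
\begin{align*}
\Area(G_t)&\le\int_t^D2\pi\big(\lambda-(1+\varepsilon)s\big)\,ds+\pi\big(\lambda-(1+\varepsilon)D\big)^2\\
&=\pi(\lambda-t-\varepsilon D)^2+\pi\varepsilon(D-t)^2 .
\end{align*}
The sets $E\cap G_t$ and $E\setminus G_t$ have finite perimeter. Let $T$ and $T'$ be their push-forwards under $\Psi$. Every point of $E\setminus G_t$ is within distance $t$ of $\mathcal C\setminus G_0\subset\mathcal C\setminus E$, and hence of $\partial E$. Thus $\spt T'\subset\{d\le t\}$.
\end{proof}

\subsection{Comparison with the hexagonal bound}
A plane disc of area greater than $2\sqrt3\,(n-1)$ has a translate that contains at least $n$ points of the hexagonal lattice with minimal distance $2$, by averaging over translations. Therefore
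\begin{equation}\label{eq:upperP}
P_n\le2\pi(1+b),\qquad\text{where }b:=\sqrt{2c\,(n-1)} .
\end{equation}

\begin{proposition}[Length under condition (V)]\label{prop:V}
If \textup{(V)} holds, then $\Len(K)>2\pi(2+b)\ge2\pi+P_n$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cone} with $t:=2-R$ and $\varepsilon:=1.11/D$. Let $S_0$ be a mass-minimizing integral current with $\partial S_0=\partial T$, and write $\Mass(S_0)=\pi\varrho^2$ with $\varrho\ge0$. Since $(D-t)^2/D\le R^2/2=2/3$, we have
\begin{equation}\label{eq:upper}
\varrho^2\le(\lambda-t-1.11)^2+0.74,\qquad\lambda-t-1.11>0 .
\end{equation}
We now bound $\varrho$ from below.

\emph{Step 1: the minimal surface.} The current $S:=S_0+T'$ has boundary $K$. In the open set $\{d>t\}$ it coincides with $S_0$, which has no boundary there. By Fleming's interior regularity theorem \cite{Fleming}, in this set it is a smooth embedded oriented minimal surface with locally constant multiplicity. Across a sheet of multiplicity $j$ the function $u$ of Section~\ref{sec:select} jumps by $j$, so exactly $j$ lifts of the sheet belong to $\Sigma(S)$. Thus the part $\Sigma$ of $\Sigma(S)$ over $\{d>t\}$ is a properly embedded minimal surface, and $\pr$ carries its area measure to the mass measure of $S_0$ on $\{d>t\}$.

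By Lemma~\ref{lem:select} we can choose one point of $\Sigma$ on each $\Lambda_i$. These $n$ points form a set $Z$. By \eqref{eq:standing} it satisfies (B), and all its cells lie over $\{d>t\}$. If two neighbours had distance less than $2$, the segment between them would lie in $\pr^{-1}(U)$, contrary to \eqref{eq:tubes}. So (S) holds as well.

\emph{Step 2: the weight.} Let $x\in C_{pq}$ have distance $r>0$ from $p$, and let $y\in W_{pq}$ be the point on the ray from $p$ through $x$. Inequality \eqref{eq:three}, applied at $y$ to $p$, $q$, and an arbitrary point of $K$, gives $d(y)\ge R$. Hence $d(x)\ge R-(R-r)=r$. On the whole cell we also have $d(x)>2-r$. It follows that $d>1$ on all cones, and that $r>2-d$ on $F_p$. Proposition~\ref{prop:weighted} therefore implies
\begin{equation}\label{eq:w}
2\pi c\,n\le\int_\Sigma w(d)\,dA,\qquad\text{where }
w(s):=\begin{cases}0&\text{for }s\le t,\\ 1-\beta(2-s)^2&\text{for }t<s\le1,\\ 1&\text{for }s>1.\end{cases}
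\end{equation}
The function $w$ is nondecreasing, and $dw$ is a probability measure on $[t,1]$. Its variance is at most $(R-1)^2/4<0.006$. Its mean is $t+\eta$ with
\[
\eta=\int_t^1(1-w)\,ds=\frac\beta3(R^3-1)>0.046 .
\]

\emph{Step 3: decay of area.} For $s\ge t$ let $A(s)$ be the mass of $S_0$ in $\{d>s\}$. For almost every $s>t$ the restriction of $S_0$ to this set is a mass-minimizing integral current whose boundary has mass at most $-A'(s)$. That boundary decomposes into closed curves without loss of mass, and by Theorem~\ref{thm:resh} a closed curve of length $\ell$ in $\R^3$ bounds a current of mass at most $\ell^2/(4\pi)$. Hence $4\pi A\le(A')^2$ almost everywhere. Since $A$ is nonincreasing and $A(t)\le\pi\varrho^2$, integration gives $A(s)\le\pi(\varrho-(s-t))_+^2$. Inserting this into \eqref{eq:w}, we find
\[
b^2+2c=2cn\le\frac1\pi\int A(s)\,dw(s)\le\int\big(\varrho-(s-t)\big)^2\,dw(s)\le(\varrho-\eta)^2+0.006 .
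\]
As $2c>1.1$, $\varrho\ge0$, and $\eta<1$, this implies $\varrho\ge\eta+\sqrt{b^2+1}$. So
\[
\varrho^2\ge(b+0.046)^2+1 .
\]
Comparing with \eqref{eq:upper} and using $t>0.845$, we obtain $\lambda>b+0.046+t+1.11>b+2$. The second inequality of the proposition is \eqref{eq:upperP}.
\end{proof}

\section{Punctures of the least-area disc}\label{sec:disc}

\subsection{Separation of the punctures}
Let $\Phi\colon\D\to\R^3$ be a Douglas--Rad\'o least-area disc with boundary $K$. For a regular real-analytic Jordan curve in $\R^3$, such a disc is analytic up to the boundary \cite{Lewy} and has no branch points, neither in the interior \cite{Osserman,Alt,Gulliver} nor on the boundary \cite{GL}. So $\Phi$ is a minimal immersion, and $\D$ with the induced length metric is $\mathrm{CAT}(0)$. The disc may intersect itself.

Lemma~\ref{lem:select} applies to the current $S$ defined by $\Phi$. Choose $\tilde p_i\in\Sigma(S)\cap\Lambda_i$, put $p_i:=\pr\tilde p_i\in J$, and choose $z_i\in\Phi^{-1}(p_i)$, for $i=1,\dots,n$.

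\begin{proposition}[Separated punctures]\label{prop:sep}
If two of the points $z_1,\dots,z_n$, with different indices, have distance less than $2$ in the induced metric, then \textup{(V)} holds.
\end{proposition}

\begin{proof}
Let these points be $z_1$ and $z_2$. Call a point of $\Phi(\D)\setminus K$ \emph{simple} if it has exactly one preimage, and \emph{multiple} otherwise. We claim:
\begin{equation}\label{eq:claim}
\text{if $\gamma$ joins $z_1$ to $z_2$ and $\Phi\circ\gamma$ lies in $U$, then $\Phi\circ\gamma$ contains a multiple point.}
\end{equation}
Near a simple point the image of $\Phi$ is a single embedded sheet. Near any lift of such a point, $u$ thus takes exactly two values $j-1$ and $j$. Call $j$ the \emph{level} of the lift. The level is locally constant, it increases by one under $\vartheta$, and it equals $1$ precisely on $\Sigma(S)$. Suppose that $\Phi\circ\gamma$ consisted of simple points. Its lift starting at $\tilde p_1$ would then end at the lift of $p_2$ of level $1$, which is $\tilde p_2$. This contradicts \eqref{eq:tubes} and proves \eqref{eq:claim}.

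Write $|p_1-p_2|=2\delta<2$. For $m=(1-\theta)p_1+\theta p_2$ we have
\begin{equation}\label{eq:stewart}
|x-m|^2=(1-\theta)|x-p_1|^2+\theta|x-p_2|^2-4\theta(1-\theta)\delta^2\qquad\text{for all }x\in\R^3.
\end{equation}
We distinguish two cases.

\emph{Case I: $\delta^2\ge7/40$.} Let $\gamma$ be a shortest path from $z_1$ to $z_2$. For every point $y$ of $\Phi\circ\gamma$ the distances $a_i:=|y-p_i|$ satisfy $a_1+a_2<2$, so $y\in U$. By \eqref{eq:claim} we can choose $y$ to be multiple. Put $\theta:=a_1/(a_1+a_2)$ and $\tau:=4\theta(1-\theta)\in[0,1]$, and define $m$ as above. By \eqref{eq:stewart} and \eqref{eq:standing},
\[
|y-m|^2=a_1a_2-\tau\delta^2\le\tau(1-\delta^2),\qquad d(m)>D:=\sqrt{4-\tau\delta^2}\in[\sqrt3,2].
\]
By Lemma~\ref{lem:point} with $j=2$, the disc has area at least $2\pi(4-\tau)$ in $B_D(m)$. Lemma~\ref{lem:visual} then gives
\[
\Big(\frac{\Theta(m)}{2\pi}-1\Big)D\ \ge\ \frac{2(4-\tau)-D^2}D=\frac{4-\tau(2-\delta^2)}D .
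\]
The function $\tau\mapsto4-\tau(2-\delta^2)-1.11\sqrt{4-\tau\delta^2}$ has derivative at most $-1+1.11/(2\sqrt3)<0$ on $[0,1]$. Its value at $\tau=1$ is at least
\begin{equation}\label{eq:number}
2.175-1.11\sqrt{3.825}>0 .
\end{equation}
Hence (V) holds.

\emph{Case II: $\delta^2<7/40$.} Let $m$ be the midpoint of $p_1$ and $p_2$, and put $D^2:=153/40=3.825$ and $s^2:=33/40$. By \eqref{eq:stewart} we have $d(m)>D$ and $p_1,p_2\in B_s(m)\subset U$.

If $B_s(m)$ contains a multiple point, then by Lemma~\ref{lem:point} the disc has area at least $2\pi(D^2-s^2)=6\pi$ in $B_D(m)$. By Lemma~\ref{lem:visual} and \eqref{eq:number},
\[
\Big(\frac{\Theta(m)}{2\pi}-1\Big)D\ge\frac{6-D^2}D=\frac{2.175}{\sqrt{3.825}}>1.11 .
\]

If $B_s(m)$ contains no multiple point, then \eqref{eq:claim} shows that $z_1$ and $z_2$ lie in different components of $\Phi^{-1}(B_s(m))$. By Lemma~\ref{lem:point} each of these has area at least $\pi(s^2-\delta^2)>26\pi/40$. Lemma~\ref{lem:visual}, now applied to $B_s(m)$, gives $\Theta(m)/(2\pi)\ge52/33$. Therefore
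\[
\Big(\frac{\Theta(m)}{2\pi}-1\Big)D\ge\frac{19}{33}\sqrt{3.825}>1.12 .
\]
So (V) holds in this case, too.
\end{proof}

\subsection{The length bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \eqref{eq:standing}. If (V) holds, the inequality follows from Proposition~\ref{prop:V}. Otherwise, by Proposition~\ref{prop:sep}, the points $z_1,\dots,z_n$ have mutual distances at least $2$ in the induced metric on $\D$. Their distances from $\partial\D$ are at least $2$ as well, because $p_i\in J$.

Theorem~\ref{thm:resh} provides a convex set $G\subset\R^2$ of perimeter $\Len(K)$ and a $1$-Lipschitz map of $G$ onto $\D$ that takes $\partial G$ to $\partial\D$. Choose preimages $y_i\in G$ of the points $z_i$. They are at distance at least $2$ from each other and from $\partial G$. The discs $B_1(y_i)$ are therefore disjoint, and their convex hull has perimeter at least $P_n$. The outer parallel set of this hull at distance $1$ is convex, lies in $G$, and has perimeter at least $P_n+2\pi$. Since perimeter is monotone on convex sets, $\Len(K)\ge P_n+2\pi$.

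The statement about equality is Lemma~\ref{lem:sharp} below.
\end{proof}

\appendix
\section{Links that attain the bound}\label{sec:sharp}

\begin{lemma}\label{lem:sharp}
For every $n\ge1$ there is a two-component link $K\cup J$ of thickness one with $|\lk(K,J)|=n$ and $\Len(K)=2\pi+P_n$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_n\in\R^2$ be the centres of a configuration realizing $P_n$, and let $r_0:=\max_i|y_i|$. Let $K\subset\R^2\times\{0\}$ be the outer parallel curve at distance $2$ of their convex hull. It has length $2\pi+P_n$ and curvature at most $1/2$. For small $\varepsilon>0$ consider the strands
\[
s\mapsto\big(\psi(s)\,y_i,\ s\big),\qquad\psi(s):=1+\varepsilon(|s|-2)_+^2 .
\]
They have curvature at most $2\varepsilon r_0$ and stay at distance at least $2$ from $K$, with equality for some of them at $s=0$.

They also stay at distance at least $2$ from each other. Indeed, let $i\neq j$, $\delta:=|s-s'|\le2$, and $v:=(|s|-2)_+$. Then
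\[
|\psi(s)y_i-\psi(s')y_j|\ge2+2\varepsilon v^2-\varepsilon r_0(2v\delta+\delta^2)\ge2-\varepsilon\big(r_0+r_0^2/2\big)\delta^2\ge2-\delta^2/4
\]
for small $\varepsilon$, and $(2-\delta^2/4)^2+\delta^2\ge4$.

Follow the strands in both directions until $\psi$ reaches a large fixed value. If $\varepsilon$ is small, their ends are nearly vertical, far from each other, and far from $K$. Join the upper ends cyclically to the lower ends by widely separated arcs of small curvature which stay far from the convex hull of $K$. This produces a knot $J$ that crosses the flat disc bounded by $K$ exactly $n$ times, always upwards. Thickness is the minimum of the least radius of curvature and half the length of the shortest doubly critical chord \cite{LSDR,CKS}, so $K\cup J$ has thickness one.
\end{proof}

\end{document}
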